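\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\def\la{\lambda}
\def\be{\beta}
\def\er{\varepsilon}
\def\ka{\varkappa}
\def\ph{\varphi}
\def\de{\delta}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Rot}{Rot}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title{Non-uniqueness of Leray--Hopf solutions with smooth data and no force for dyadic models and for an averaged Navier--Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth solution of an unforced equation of Navier--Stokes type can blow up and then branch into a continuum of Leray--Hopf solutions. For every supercritical exponent this happens on an open set of two-component dyadic models and an open set of data. It also happens for an averaged three-dimensional Navier--Stokes equation in the sense of Tao, all of whose Leray--Hopf solutions satisfy the energy equality. For $\be>3$ we obtain non-uniqueness already in the scalar Desnyansky--Novikov--Obukhov model, with data on a single mode.
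\end{abstract}

\section*{Introduction}

Let $\la>1$, $\be>0$ and $k_n=\la^{\be n}$. Filonov and Khodunov \cite{FK} studied the dyadic model of Desnyansky and Novikov \cite{DN},
\begin{equation}\label{KP}
\dot u_n+\la^{2n}u_n=k_nu_{n-1}^2-k_{n+1}u_nu_{n+1}+f_n,\qquad u_n(0)=a_n,\quad n\ge1,
\end{equation}
where $u_0\equiv0$. For $f=0$ it is the simplest member of the following family. Let $\mathcal Q_m$ be the finite-dimensional space of homogeneous quadratic maps $Q=(Q^0,Q^1)$ of $\R^m\times\R^m$ into itself such that $Q(\xi)\cdot\xi\equiv0$, with the norm $\|Q\|=\max_{|\xi|=1}|Q(\xi)|$. For $Q\in\mathcal Q_m$ and $u_n(t)\in\R^m$ consider the system
\begin{equation}\label{sys}
\begin{cases}
\dot u_n+\la^{2n}u_n=N_n(u):=k_nQ^0(u_n,u_{n+1})+k_{n-1}Q^1(u_{n-1},u_n),\\
u_n(0)=a_n,\qquad n\ge1,
\end{cases}
\end{equation}
the last term being omitted for $n=1$.

Put $\H=l_2(\mathbb N;\R^m)$ and $(Au)_n=\la^{2n}u_n$, and denote the standard basis of $\H$ by $\psi_{n,j}$. The nonlinearity has the two properties of the Navier--Stokes nonlinearity that are singled out in \cite{FK}:
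$$
(N(u),u)=0,\qquad \|N(u)\|\le C\|A^{\sigma_1}u\|\,\|A^{\sigma_2}u\|,\quad \sigma_1+\sigma_2=\be/2 .
$$
Space dimension $d$ corresponds to $\be=(d+2)/2$, so $\be=5/2$ is the three-dimensional case. We call $a$ \emph{smooth} if it belongs to $D(A^s)$ for all $s$.

\begin{defi}\label{def}
A Leray--Hopf solution of \eqref{sys} with $a\in\H$ is a sequence of functions $u_n\in C^1[0,\infty)$ which satisfies \eqref{sys} and the inequality
\begin{equation}\label{ei}
\|u(t)\|^2+2\int_0^t\|A^{1/2}u\|^2d\tau\le\|a\|^2,\qquad t\ge0 .
\end{equation}
In the presence of a force, $2\int_0^t(f,u)\,d\tau$ is added on the right.
\end{defi}

Such solutions always exist. For $\be\le2$ they are unique. Indeed, the difference $z=u-v$ of two of them satisfies
$$
|(N(u)-N(v),z)|\le C\bigl(\|A^{1/2}u\|+\|A^{1/2}v\|\bigr)\|z\|\,\|A^{1/2}z\|,
$$
and Gronwall's inequality applies. For $\be>2$ the following is known about \eqref{KP}.

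\begin{theorem}[\cite{F,FK}]\label{known}
Let $\la>1$, $\be>2$.

1) If $f=0$ and $a_n=o(\la^{(2-\be)n})$, then \eqref{KP} has only one Leray--Hopf solution.

2) There are $T>0$ and $f$ with $\sum_n\la^{-2n}\int_0^Tf_n^2\,dt<\infty$ for which \eqref{KP} with $a=0$ has two Leray--Hopf solutions on $[0,T]$.
\end{theorem}

The force in 2) is singular at $t=0$, and \cite{FK} asks what happens for forces that decrease rapidly in $n$. The proof of 1) uses the preservation of positivity, which \cite{FK} regards as an accident of the model. Behind this lies the question whether an equation with the structure of the Navier--Stokes system determines its Leray--Hopf solution when the data and the force are smooth.

In later examples of non-uniqueness the singularity is also present from the start. Palasek \cite{P1} treated the unforced Obukhov model with data of critical regularity. For the Navier--Stokes equations, following the program of Jia and \v Sver\'ak \cite{JS}, non-uniqueness was obtained with a singular force in \cite{ABC}, and with singular data and no force in \cite{HWY,HQSZ,CIJP}. With smooth data a solution has to blow up before it can branch. This scenario is mentioned as a natural possibility in \cite{IJP}. Blow-up alone is not enough: for $\be>3$ smooth solutions of \eqref{KP} with $f=0$ can blow up \cite{Ch}, and their continuation is unique by Theorem \ref{known}.

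Our main result is that the scenario does occur for every $\be>2$, and that it is stable with respect to both the data and the equation.

\begin{theorem}\label{main}
Let $\be>2$, $m\ge2$ and $\la\ge\la_0(\be)$. There are a non-empty open set $\mathcal O\subset\mathcal Q_m$ and an open set $\mathcal A\subset D(A^\be)$, containing sequences with only three non-zero entries, with the following properties. For $Q\in\mathcal O$ and $a\in\mathcal A$ there are times $0<T<T_1$ such that

1) all Leray--Hopf solutions of \eqref{sys} coincide on $[0,T]$; they are smooth on $[0,T)$ if $a$ is smooth; and $\|A^{1/2}u(t)\|\to\infty$ as $t\uparrow T$;

2) there is a continuum of Leray--Hopf solutions, and for every $\theta\in\R$ one of them satisfies
$$
\bigl\|u(T_1)-\|a\|(\cos\theta\,\psi_{1,1}+\sin\theta\,\psi_{1,2})\bigr\|\le\|a\|/10 .
$$

Moreover, if $m\ge3$, then $\mathcal O$ contains a map $Q$ for which every Leray--Hopf solution, with any $a\in\H$, belongs to $C([0,\infty);\H)$ and satisfies \eqref{ei} with equality.
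\end{theorem}

Thus the solutions differ at the largest scale. The mode which carries almost all of the energy can point in any direction of a plane.

The same holds for a partial differential equation in $\R^3$. Tao \cite{T} introduced averages $\tilde B$ of the Euler bilinear operator over rotations, dilations and Fourier multipliers of order zero (see \S\ref{s6}). They inherit all estimates of the Euler operator in the spaces $W^{s,p}$, $1<p<\infty$. He proved that the corresponding averaged Navier--Stokes equation can blow up.

\begin{theorem}\label{avg}
Let $0<\alpha<5/4$, for instance $\alpha=1$. There are a symmetric averaged Euler bilinear operator $\tilde B$ with $(\tilde B(u,u),u)=0$, and an open set $\mathcal A$ of divergence-free fields in $H^5(\R^3)$, containing Schwartz fields, such that for $a\in\mathcal A$ the problem
\begin{equation}\label{ans}
\partial_tu+(-\Delta)^\alpha u=\tilde B(u,u),\qquad u(0)=a,
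\end{equation}
has the properties 1) and 2) of Theorem \ref{main}. Here $A=(-\Delta)^\alpha$, and $\psi_{1,1}$, $\psi_{1,2}$ are two fixed orthonormal Schwartz fields. Every Leray--Hopf solution of \eqref{ans} belongs to $C([0,\infty);L_2)$ and satisfies the energy equality.
\end{theorem}

Consequently, uniqueness for smooth data cannot be deduced from the orthogonality relation and the Sobolev estimates of the nonlinear term, even among solutions with energy equality. Nor can one select a solution by a criterion based on the loss of energy in \eqref{ei}.

The models in these two theorems are designed for the purpose. For $\be>3$ a classical model suffices. Adding the Obukhov nonlinearity to \eqref{KP} gives the mixed model (see \cite{KZ})
\begin{equation}\label{mix}
\dot u_n+\la^{2n}u_n=k_nu_{n-1}(u_{n-1}-bu_n)-k_{n+1}u_{n+1}(u_n-bu_{n+1}),\qquad u_0\equiv0 .
\end{equation}
This is \eqref{sys} with $m=1$, and $b=0$ gives \eqref{KP}.

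\begin{theorem}\label{scalar}
Let $\la>1$, $\be>3$, $\la<b<\la^{\be/3}$ and $0<\sigma<1/2$. There are $t_*>0$ and $M>0$ with the following property. Let $a_1\ge M$ and $a_n\ge ba_{n+1}\ge0$ for all $n$; for example, $a=(M,0,0,\dots)$. Then for every $\theta\in[\sigma,1-\sigma]$ the system \eqref{mix} has a non-negative Leray--Hopf solution with $\|u(t_*)\|=\theta\|a\|$. These solutions are bounded in $D(A^{1/2})$ and satisfy the energy inequality between any two times.
\end{theorem}

In particular, positivity by itself does not give uniqueness.

\begin{rem}
A finitely supported $a$ is reached from zero along $u(t)=ta$, $0\le t\le1$, by means of the force $f=a+tAa-t^2N(a)$. Put $f=0$ for $t>1$. Then Theorems \ref{main} and \ref{scalar} give non-uniqueness with zero data and a bounded force that has finitely many non-zero components. This answers the question of \cite{FK} for the family \eqref{sys}. We do not settle it for the particular system \eqref{KP}, and we claim nothing about the true Navier--Stokes equations.
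\end{rem}

We mention some results on blow-up. Non-negative solutions of \eqref{KP} with $f=0$ stay smooth for $\la=2$, $\be\le5/2$ \cite{BMR}, and for large $\la$, $\be\le3$ \cite{Z}. Blow-up in the three-dimensional range was proved in \cite{T} for a vector-valued model, and in \cite{P2} for a forced Obukhov model with super-exponential frequencies. For the Navier--Stokes equations, blow-up with a smooth force is claimed in \cite{O}, and an unforced result has been announced by Alp\"oge and Buckmaster (see \cite[\S1]{GYSHA}).

Cheskidov, Dai and Palasek \cite{CDP} announced blow-up for a mixed scalar model with $\la=2$ and $\be$ near $5/2$. There a small Desnyansky--Novikov term creates a seed which the Obukhov term amplifies. We use the same mechanism before the time $T$, with an independent proof for large $\la$. The same paper constructs solutions of the Obukhov model which gain energy from infinite frequency; these violate \eqref{ei}. Non-unique continuation after blow-up was observed numerically in an inviscid shell model by Mailybaev \cite{M}. We know of no earlier proof that Leray--Hopf solutions of an unforced equation of the form \eqref{sys} or \eqref{ans} can branch from smooth data.

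\subsection*{Idea of the proof}

In Theorem \ref{main} write $u_n=(x_n,w_n)$. First a cascade in the variables $x_n$ runs to $n=\infty$ in a finite time $T$. It takes with it only a small part of the energy of each shell. It leaves behind positive amplitudes $x_n(T)$ for which the ratio $k_nx_n(T)/\la^{2n}$ of the nonlinear and viscous rates grows geometrically.

The coupling with $w_n$, made of an amplifier and a rotor in the terminology of \cite{T}, renders this state unstable. The argument $\theta_n$ of $x_n+iw_n$ obeys approximately
$$
\dot\theta_n=\gamma_n(\sin\theta_n+g_n\sin\theta_{n+1}),\qquad \sum\gamma_n^{-1}<\infty ,
$$
with small $g_n>0$. These equations describe a row of dominoes, each of which knocks down the previous one in the direction of its own fall. A push at the shell $N$ disappears in $\H$ as $N\to\infty$, but it reaches the first shell in a bounded time and keeps its sign. The idea of an error travelling back from small scales is due to Lorenz \cite{L}, and it also underlies \cite{P1}. The second front is much faster than all other interactions, so behind it an energy bound is all we need.

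In Theorem \ref{scalar} the system acts as a nonlinear diffusion for $b^nu_n$. This diffusion needs a boundary condition at $n=\infty$, and the condition may be either reflecting or absorbing.

{\bf Plan of the paper.} Theorem \ref{scalar} is proved in \S\ref{s1}. In \S\ref{s2} we formulate Theorem \ref{abs}, which covers both \eqref{sys} and \eqref{ans}. It is proved in \S\S\ref{s3},\,\ref{s4}. The energy equality is established in \S\ref{s5}, which completes the proof of Theorem \ref{main}. In \S\ref{s6} we derive Theorem \ref{avg}.

\section{The scalar model}\label{s1}

In this section $C$ depends only on $\la,\be,b$. Put $d_n=u_n-bu_{n+1}$. Fix $N$ and $s\in[0,\infty)$, and let $\chi$ be the indicator function of $(s,\infty)$. Consider the truncated system
\begin{equation}\label{trunc}
\dot u_n+\la^{2n}u_n=k_nu_{n-1}d_{n-1}-W_n,\qquad u_n(0)=a_n,\qquad 1\le n\le N,
\end{equation}
where $u_0=u_{N+1}=0$ and
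$$
W_n=k_{n+1}u_{n+1}d_n\quad(n<N),\qquad W_N=\chi(t)k_{N+1}u_N^2 .
$$
Up to the time $s$ this is the Galerkin system. Afterwards energy leaves through the last mode, as in \cite{BMR}. With $\Pi_n=u_nW_n$ and $\Pi_0=0$ we have
\begin{equation}\label{bal1}
\tfrac12(u_n^2)\dot{}+\la^{2n}u_n^2=\Pi_{n-1}-\Pi_n .
\end{equation}

\begin{lemma}\label{l11}
The solution of \eqref{trunc} is global, $d_n\ge0$, and $0\le u_n\le b^{1-n}a_1$.
\end{lemma}

\begin{proof}
On the cone $\{d_1,\dots,d_N\ge0\}$ all $u_n$ and $W_n$ are non-negative. For $n<N$,
$$
\dot d_n=k_nu_{n-1}d_{n-1}-(k_{n+1}u_{n+1}+bk_{n+1}u_n+\la^{2n})d_n+bW_{n+1}+b(\la^2-1)\la^{2n}u_{n+1},
$$
and $d_N=u_N$. Hence $\dot d_n\ge0$ on the face $d_n=0$ for every $n\le N$, and the cone is invariant. In the cone $\dot u_1\le0$ and $u_{n+1}\le u_n/b$.
\end{proof}

\begin{lemma}\label{l12}
If $s=0$, then $F_n:=k_n\int_0^\infty u_n^3\,dt\le C\|a\|^2$ for all $n\le N$.
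\end{lemma}

\begin{proof}
By \eqref{bal1}, the integrals over $(0,\infty)$ of the non-negative functions $\Pi_n$ and $\la^{2n}u_n^2$ do not exceed $\|a\|^2/2$. Following \cite{Ch}, we differentiate $u_nu_{n+1}$. For $n<N$,
$$
(u_nu_{n+1})\dot{}+(1+\la^2)\la^{2n}u_nu_{n+1}\ge k_{n+1}u_n^2d_n-u_{n+1}W_n-u_nW_{n+1}.
$$
Here $u_{n+1}W_n\le\Pi_n$. Since $W_{n+1}\le k_{n+2}u_{n+1}^2$, we also have
$$
u_nW_{n+1}=b\Pi_{n+1}+d_nW_{n+1}\le b\Pi_{n+1}+\la^\be\Pi_n .
$$
Therefore $k_{n+1}\int_0^\infty u_n^2d_n\,dt\le C\|a\|^2$. This is true for $n=N$ as well, because $k_{N+1}u_N^2d_N=\Pi_N$. Now $u_n^3-b^3u_{n+1}^3\le3u_n^2d_n$ gives
$$
F_n\le C\|a\|^2+b^3\la^{-\be}F_{n+1},\qquad F_{N+1}=0,
$$
and $b^3<\la^\be$ by assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scalar}]
As $b>\la$, Lemma \ref{l11} gives $\|A^{1/2}u\|^2\le C_1\|a\|^2$. Put $t_*=\sigma/(2C_1)$. If $s=t_*$, then by \eqref{bal1}
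$$
\|u(t_*)\|^2\ge\sum_{n\le N}a_n^2-\sigma\|a\|^2>(1-\sigma)^2\|a\|^2
$$
for large $N$. If $s=0$, then the monotonicity of $\|u\|$, H\"older's inequality and Lemma \ref{l12} give
$$
t_*\|u(t_*)\|^2\le\int_0^{t_*}\|u\|^2dt\le t_*^{1/3}\sum_n(F_n/k_n)^{2/3}\le Ct_*^{1/3}\|a\|^{4/3}.
$$
So in this case $\|u(t_*)\|<\sigma\|a\|$, provided $M$ is large.

The vector $u(t_*)$ depends continuously on $s$. Hence for each large $N$ some $s\in[0,t_*]$ gives $\|u(t_*)\|=\theta\|a\|$. For fixed $n$ the corresponding functions $u_n$, $N>n$, are uniformly Lipschitz and bounded by $b^{1-n}a_1$. Thus a subsequence converges in $D(A^{1/2})$, locally uniformly in $t$. The limit solves \eqref{mix}, has the prescribed norm at $t_*$, and inherits from \eqref{bal1} the energy inequality between any two times.
\end{proof}

\section{Abstract setting}\label{s2}

Let $A\ge0$ be a self-adjoint operator in a real Hilbert space $\H$. Let $\H_{n,j}$, $n\ge1$, $1\le j\le m$, be mutually orthogonal closed subspaces which reduce $A$, and suppose that for some $c\ge1$
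$$
c^{-1}\la^{2n}\le A\le c\la^{2n}\quad\text{on }\H_{n,j}.
$$
Fix unit vectors $\psi_{n,j}\in\H_{n,j}$, and identify their span for fixed $n$ with $\R^m$. For $u\in\H$ denote by $U_n$ its projection on $\H_n=\bigoplus_j\H_{n,j}$, by $U_\perp$ its projection on the orthogonal complement of all $\H_n$, and by $u_n\in\R^m$ the vector of coordinates $(u,\psi_{n,j})$. The projections of the data are written $a_n$, $a_\perp$, and $|\cdot|$ is the norm of a projection. Consider the system
\begin{equation}\label{asys}
\dot U_n+AU_n=N_n(u),\quad U_n(0)=a_n,\qquad U_\perp(t)=e^{-tA}a_\perp .
\end{equation}
Leray--Hopf solutions are defined as in Definition \ref{def}. The system \eqref{sys} is the case $\H_n=\R^m$. The component $U_\perp$ satisfies the energy equality by itself, and we disregard it in the energy estimates.

From now on $\be>2$, $m\ge2$, and
$$
\ka=\la^\be,\quad \ph=\frac1{\log\ka},\quad L=\ka\ph,\quad \er=e^{-L},\quad G=\ka^7,\quad g=L^{-2}.
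$$
Thus $k_n=\ka^n$. The number $\la$ is large. The symbol $o(1)$ refers to $\la\to\infty$ with $\be$ fixed, and is uniform in everything else. In \S\S\ref{s3},\,\ref{s4} the constants $C$ and those in $O(\cdot)$ are absolute. Note that $\ph\to0$, $L/\la^2\to\infty$, and $\er$ is smaller than any fixed negative power of $\ka$.

Define $Q_*\in\mathcal Q_m$ at the point $\bigl((x,w,\dots),(\hat x,\hat w,\dots)\bigr)$ by
\begin{align*}
Q_*^0&=\bigl(-\hat x(\hat x+\er x)-Gw(w+g\hat w),\ Gx(w+g\hat w),\ 0,\dots,0\bigr),\\
Q_*^1&=\bigl(x(\hat x+\er x),\ 0,\dots,0\bigr),
\end{align*}
and put $a^*=\psi_{1,1}+\frac\ph2\psi_{2,1}+\er^{1/2}\psi_{3,1}$.

\begin{theorem}\label{abs}
Let $\la\ge\la_0(\be)$. There are $\de>0$ and $X_*>0$ such that the assertions 1) and 2) of Theorem \ref{main} hold for \eqref{asys} whenever $\|Q-Q_*\|\le\de$ and, for some $X\ge X_*$,
\begin{equation}\label{data}
|a_\perp|\le\de X,\qquad |a_n-Xa^*_n|\le\de X\ka^{-2n}\quad(n\ge1).
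\end{equation}
\end{theorem}

Since $A^\be\ge c^{-\be}\ka^{2n}$ on $\H_n$, the condition \eqref{data} holds in a neighbourhood of $Xa^*$ in $D(A^\be)$. We will have $\de\le\er^3$.

Write
$$
x_n=(u,\psi_{n,1}),\quad w_n=(u,\psi_{n,2}),\quad V_n=U_n-x_n\psi_{n,1},\quad e_n=\Bigl(\sum_{l\ge n}|U_l|^2\Bigr)^{1/2},
$$
and let $x_0=0$, $e_0=e_1$. Then $|w_n|\le|V_n|$, and \eqref{asys} takes the form
\begin{align}
\dot x_n&=k_{n-1}x_{n-1}(x_n+\er x_{n-1})-k_nx_{n+1}(x_{n+1}+\er x_n)\notag\\
&\qquad-Gk_nw_n(w_n+gw_{n+1})+r_n',\label{xeq}\\
\dot V_n&=Gk_nx_n(w_n+gw_{n+1})\psi_{n,2}+r_n''.\label{Veq}
\end{align}
The remainders collect the viscous term and the contribution of $Q-Q_*$, so
\begin{equation}\label{rem}
|r_n'|,\ |r_n''|\le r_n:=c\la^{2n}e_n+2\de k_ne_{n-1}^2 .
\end{equation}
The energy balance of one shell is
\begin{equation}\label{bal}
\tfrac12(|U_n|^2)\dot{}+|A^{1/2}U_n|^2=\Pi_{n-1}-\Pi_n,
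\end{equation}
where $\Pi_0=0$ and $\Pi_n=k_nQ^1(u_n,u_{n+1})\cdot u_{n+1}=-k_nQ^0(u_n,u_{n+1})\cdot u_n$. Having both expressions, we can bound the contribution of $Q-Q_*$ to $\Pi_n$ by
$$
\de k_n(|u_n|^2+|u_{n+1}|^2)\min(|u_n|,|u_{n+1}|)\le\de k_n|u_n||u_{n+1}|(|u_n|+|u_{n+1}|).
$$
Therefore
\begin{equation}\label{flux}
|\Pi_n|\le2k_n|U_n||U_{n+1}|\bigl(|U_{n+1}|+\er|U_n|\bigr).
\end{equation}
The large constant $G$ does not enter this bound.

The Galerkin system of order $N$ consists of the equations \eqref{asys} for $n\le N$, with $U_n\equiv0$ for $n>N$. For it $\Pi_N=0$, so its solutions are global and satisfy the energy equality.

\begin{lemma}\label{tail}
Let $u$ solve \eqref{asys} or a Galerkin system, and let it satisfy the energy inequality between $t_0$ and every $t\ge t_0$. Then $e_1(t)\le e_1(t_0)$ and
$$
e_{n+1}(t)\le\Bigl(e_{n+1}(t_0)+2\er\int_{t_0}^tk_n|U_n|^2d\tau\Bigr)\exp\Bigl(2\int_{t_0}^tk_n|U_n|\,d\tau\Bigr).
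$$
\end{lemma}

\begin{proof}
Subtract the balances \eqref{bal} of the first $n$ shells from the energy inequality. By \eqref{flux}, for any $\eta>0$,
$$
e_{n+1}(t)^2\le\eta+e_{n+1}(t_0)^2+4\int_{t_0}^tk_n|U_n|\,e_{n+1}(e_{n+1}+\er|U_n|)\,d\tau=:y(t)^2 .
$$
Then $\dot y\le2k_n|U_n|(y+\er|U_n|)$ almost everywhere. Integrate this and let $\eta\to0$.
\end{proof}

\begin{lemma}\label{comp}
Let $v\in\H$. Let $u^N$ solve the Galerkin system of order $N$ on $[t_0,\infty)$, with $\|u^N(t_0)\|\le\|v\|$, and suppose that $u^N(t_0)$ and $v$ have the same projections on $\H_n$, $n<N$, and the same $\perp$-component. Then along a subsequence each $U_n^N$ converges locally uniformly, and the limit is a Leray--Hopf solution on $[t_0,\infty)$ with data $v$.
\end{lemma}

\begin{proof}
For fixed $n$ the coordinates $u^N_n$ are uniformly bounded and uniformly Lipschitz. Choose a diagonal subsequence along which they converge. Then each $N_n(u^N)$ converges, and so does $U^N_n$, by Duhamel's formula. The energy inequality follows from Fatou's lemma.
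\end{proof}

In particular, Leray--Hopf solutions of \eqref{asys} exist.

\section{The solution up to the blow-up time}\label{s3}

\begin{theorem}\label{fwd}
For suitable $\de$ and $X_*$ in Theorem \ref{abs}, every Leray--Hopf solution has a time $T\in(0,\infty)$ with the following properties. For each $t<T$ the functions $\ka^{2l}e_l$ are bounded on $[0,t]$ uniformly in $l$. The numbers $R_l=x_l(T)$ satisfy
\begin{equation}\label{prof}
R_1=(1+o(1))X,\qquad \frac\ph2\le\frac{R_{l+1}}{R_l}\le2\ph,\qquad |V_l(T)|\le2\er^3R_l .
\end{equation}
\end{theorem}

\begin{proof}
We construct times $0=t_1<t_2<\dots$, put $X_n=x_n(t_n)$, and call $[t_n,t_{n+1}]$ the $n$-th stage. On the $n$-th stage we use the weights
$$
Y_l=X_l\quad(l\le n),\qquad Y_l=\ka^{n-l}X_n\quad(l>n).
$$
Let $K=K(\la,\be)\ge1$ be the constant in \eqref{K} below; it does not depend on $n$, $\de$ or $X$. Put
$$
M_j=\exp\Bigl(4K\sum_{i>j}2^{-|i|}\Bigr)\in[1,e^{12K}],\quad j\in\mathbb Z,\qquad \omega=\de+\frac cX .
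$$
We choose $\de$ and $X_*$ so that $e^{12K}\omega\le\er^3/2$.

The induction hypothesis has two parts. First, at the time $t_n$,
\begin{gather}
|x_{n+1}/X_n-\ph/2|\le\ph^2,\qquad \er^{0.6}\le x_{n+2}/X_n\le\er^{0.4},\label{H1}\\
e_{n+j}\le\er^{3/2}\ka^{6-2j}X_n\quad(j\ge3),\qquad |V_l|\le\omega M_{l-n}Y_l\quad(l\ge1).\label{H2}
\end{gather}
Second, for all $l<n$,
\begin{equation}\label{H3}
0.8\ph\le X_{l+1}/X_l\le1.2\ph,\qquad t_{l+1}-t_l\le(k_lX_l)^{-1},
\end{equation}
and the estimates \eqref{tl}, \eqref{low} below hold on the earlier stages. For $n=1$ the hypothesis follows from \eqref{data}.

By \eqref{H3}, $k_{l+1}X_{l+1}\ge0.8L\,k_lX_l$. Hence $k_lX_l\ge\la^{2l}X$ for $l\le n$. By \eqref{tl} and \eqref{flux}, $\Pi_l\to0$ uniformly on $[0,t_n]$ as $l\to\infty$. So the energy equality holds on $[0,t_n]$, and Lemma \ref{tail} applies with $t_0=t_n$.

Put $s=k_nX_n(t-t_n)$ and $y_j=x_{n+j}/X_n$. Let $[0,s_*]$ be the largest subinterval of $[0,1]$ on which
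\begin{equation}\label{B}
\begin{gathered}
|x_l-X_l|\le\ph X_l\quad(l\le n),\qquad |V_l|\le\er^3Y_l\quad(l\le n+3),\\
\ph/4\le y_1\le2\ph,\qquad \er^{0.7}\le y_2\le\ph y_1/2,\qquad |U_{n+3}|\le\er^{0.4}X_n .
\end{gathered}
\end{equation}
These are finitely many inequalities between continuous functions. They are strict at $s=0$; for $x_l$ this follows from \eqref{low} on the earlier stages. We will show that $s_*<1$ and that all of them except $y_2\le\ph y_1/2$ remain strict on $[0,s_*]$.

{\it Step 1. High shells.} By Lemma \ref{tail},
$$
e_{n+4}\le(\er^{3/2}\ka^{-2}+2\ka^3\er^{1.8})\exp(2\ka^3\er^{0.4})X_n\le2\er^{3/2}\ka^{-2}X_n .
$$
If $e_{n+j}\le2\er^{3/2}\ka^{6-2j}X_n$ for some $j\ge4$, then the same lemma gives
$$
e_{n+j+1}\le(\er^{3/2}\ka^{4-2j}+8\er^4\ka^{12-3j})\exp(4\er^{3/2}\ka^{6-j})X_n\le2\er^{3/2}\ka^{4-2j}X_n .
$$
Hence on $[0,s_*]$
\begin{equation}\label{tl}
e_{n+j}\le2\er^{3/2}\ka^{6-2j}X_n,\qquad j\ge4 .
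\end{equation}
Together with \eqref{B} this gives $e_l\le2X_l$ for $l\le n$, and $e_{n+j}\le\ka^{6-2j}X_n$ for $j\ge0$.

{\it Step 2. The components $V_l$.} Let $l=n+j$. The last two bounds and \eqref{rem} yield
\begin{align*}
\frac{k_le_l}{k_nX_n}&\le2(0.8L)^{j},&\frac{r_l}{k_nX_nY_l}&\le\frac{2c}X\la^{2j}+C\de\ph^{-2}(0.8L)^{j}&&(j\le0),\\
\frac{k_le_l}{k_nX_n}&\le\ka^{6-j},&\frac{r_l}{k_nX_nY_l}&\le\frac cX\ka^6\Bigl(\frac{\la^2}\ka\Bigr)^j+2\de\ka^{16-2j}&&(j\ge1).
\end{align*}
Since $\la^2/\ka\le1/2$ for large $\la$, there is $K=K(\la,\be)$ such that
\begin{equation}\label{K}
\frac{Gk_le_l}{k_nX_n}\le K2^{-|j|},\qquad \frac{r_l}{k_nX_n}\le K2^{-|j|}\omega Y_l .
\end{equation}
By \eqref{Veq}, the right derivative of $|V_l|$ in $s$ is at most $K2^{-|j|}(|V_l|+|V_{l+1}|+\omega Y_l)$.

We claim that on $[0,s_*]$, for all $l\ge1$,
$$
|V_l|\le v_j(s):=\omega Y_lM_j\exp(4K2^{-|j|}s).
$$
This holds at $s=0$ by \eqref{H2}. For all large $j$ it holds on the whole interval by \eqref{tl}. Note that $v_{j+1}(s)\le\omega Y_{l+1}M_j\le v_j(s)$. So, as long as the claim holds, at a point where $|V_l|=v_j$ the right derivative of $|V_l|$ is at most $3K2^{-|j|}v_j<dv_j/ds$. Thus none of the remaining finitely many inequalities can be the first to fail. This proves the claim, and it gives
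\begin{equation}\label{Vb}
|V_l|\le\omega M_{l-n-1}Y_l\le\er^3Y_l/2,\qquad l\ge1 .
\end{equation}
For $j\le3$ we have $k_lY_l\le8\cdot2^{-|j|}k_nX_n$. By \eqref{K} and \eqref{Vb}, the last two terms of the equation \eqref{xeq} for $x_l$ are then together at most
\begin{equation}\label{err}
2G\er^6k_lY_l^2+r_l\le\er^32^{-|j|}k_nX_nY_l .
\end{equation}

{\it Step 3. Low shells.} Let $l\le n$. Then $|x_{l+1}|\le2\ph X_l$, and the first two terms in \eqref{xeq} are at most $C(L^{-1}+\ph^2)k_lX_l^2$. With \eqref{err} we obtain
\begin{equation}\label{low}
|dx_l/ds|\le C\ph^22^{l-n}X_l .
\end{equation}
Each stage has length at most $1$ in its own variable $s$. Summing over the stages $l,\dots,n$ gives $|x_l-X_l|\le2C\ph^2X_l<\ph X_l$. In particular, $y_0=1+o(1)$.

{\it Step 4. The front.} Let the prime denote $d/ds$. By \eqref{xeq} and \eqref{err},
$$
y_j'=\ka^{j-1}y_{j-1}(y_j+\er y_{j-1})-\ka^jy_{j+1}(y_{j+1}+\er y_j)+O(\er^3),\qquad j=1,2,3 .
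$$
Using \eqref{B} and \eqref{tl}, we get
\begin{equation}\label{front}
\begin{gathered}
y_1'=(1+o(1))y_1-\ka y_2^2,\qquad y_2'=(1+o(1))\ka y_1y_2,\\
y_3'=\ka^2y_2y_3+\er\ka^2y_2^2+O(\er^2).
\end{gathered}
\end{equation}
So $y_2$ increases. Since $y_2\le\ph^2$, we have $\int\ka y_2^2\,ds\le C\ph^{-1}\int y_2y_2'\,ds\le C\ph^3$. Consequently
\begin{equation}\label{y12}
y_1=(1+o(1))\frac\ph2e^s,\qquad \log y_2=\log y_2(0)+(1+o(1))\frac L2(e^s-1).
\end{equation}
As $y_2\le1$ and $\log y_2(0)\ge-0.6L$, it follows that $e^{s_*}\le2.2+o(1)$. Hence $s_*<1$, and the bounds for $y_1$ and the lower bound for $y_2$ in \eqref{B} are strict.

Next, $|y_1'/y_1|\le2+C\ka\ph^3=o(L)$, so $(y_2/y_1)'=(1+o(1))\ka y_2$. Therefore
\begin{equation}\label{I}
I(s):=\ka^2\int_0^sy_2\,ds=(1+o(1))\ka\Bigl(\frac{y_2(s)}{y_1(s)}-\frac{y_2(0)}{y_1(0)}\Bigr)\le(1+o(1))\frac L2 .
\end{equation}
The last equation in \eqref{front} and the bound $|y_3(0)|\le\er^{3/2}$ give
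\begin{equation}\label{y3}
y_3(s)=e^{I(s)}\Bigl(\er\int_0^sy_2e^{-I}I'\,ds+O(\er^{3/2})\Bigr).
\end{equation}
Thus $|y_3|\le2\er e^{I}\le\er^{1/2+o(1)}$. By \eqref{Vb}, the bound for $U_{n+3}$ in \eqref{B} is strict as well.

{\it Step 5. The next stage.} We conclude that $y_2=\ph y_1/2$ at $s=s_*$. Let $t_{n+1}$ be the corresponding time. Now $\log y_2(s_*)=o(L)$, so \eqref{H1} and \eqref{y12} give
$$
1.8-o(1)\le e^{s_*}\le2.2+o(1).
$$
Hence $X_{n+1}/X_n=y_1(s_*)\in[0.8\ph,1.2\ph]$, which proves \eqref{H3} for $l=n$.

By \eqref{I}, $I(s_*)=(1+o(1))L/2$, and $y_2\ge\ph I/(8\ka)$ on $[0,s_*]$. So the integral in \eqref{y3} at $s=s_*$ is at least $\ph/(16\ka)$, and $y_3(s_*)=\er^{1/2+o(1)}$. This proves \eqref{H1} for $n+1$. The first part of \eqref{H2} for $n+1$ follows from \eqref{tl}. The second follows from \eqref{Vb}, because the weights $Y_l$ do not decrease when $n$ is replaced by $n+1$. The induction is complete.

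By \eqref{H3}, $T=\lim t_n$ is finite. The bound for $\ka^{2l}e_l$ follows from \eqref{tl}. Letting $n\to\infty$ in \eqref{B} and \eqref{Vb}, we get $|R_l-X_l|\le\ph X_l$ and $|V_l(T)|\le\er^3X_l$. Together with \eqref{H3} this gives \eqref{prof}.
\end{proof}

\begin{proof}[Proof of assertion 1) of Theorem \ref{abs}]
Take two Leray--Hopf solutions, and let $t$ be smaller than both of their times $T$. On $[0,t]$ the numbers $k_l|U_l|$ are bounded for both solutions. By Duhamel's formula their difference $Z$ satisfies
$$
\sup_l|Z_l(\tau)|\le C(t)\int_0^\tau\sup_l|Z_l|\,d\tau',\qquad \tau\le t,
$$
so $Z=0$ on $[0,t]$. Since \eqref{prof} is incompatible with the boundedness of $\ka^{2l}e_l$, the two times $T$ are equal. By continuity the solutions coincide on $[0,T]$.

Let $a$ be smooth, and suppose that $e_l\le C(t)\ka^{-pl}$ on $[0,t]$ for some $p\ge2$. Then Lemma \ref{tail} with $t_0=0$ gives the same bound with $2p-1$ in place of $p$. By iteration, $u$ is bounded in every $D(A^s)$ on $[0,t]$, $t<T$. Finally, $\la\ph/2>1$, so \eqref{prof} gives $\|A^{1/2}u(T)\|=\infty$. By Fatou's lemma $\|A^{1/2}u(t)\|\to\infty$ as $t\uparrow T$.
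\end{proof}

\section{Continuation beyond the blow-up time}\label{s4}

Fix $N\ge2$ and $\zeta\in[-\pi/2,\pi/2]$. In this section $u$ denotes the solution on $[T,\infty)$ of the Galerkin system of order $N$ with the following data at the time $T$. The components $U_\perp$ and $U_l$, $l<N$, are those found in \S\ref{s3}, and
$$
U_N(T)=R_N(\cos\zeta\,\psi_{N,1}+\sin\zeta\,\psi_{N,2}).
$$
This change does not increase the norm. Put
$$
\gamma_l=Gk_lR_l,\qquad J_l=[T,T+L^3/\gamma_l],\qquad z_l=x_l+iw_l .
$$
By \eqref{prof}, $L/2\le\gamma_{l+1}/\gamma_l\le2L$. In particular, $J_{l+1}\subset J_l$.

\begin{lemma}\label{l41}
On $J_l$, $l\le N$, we have $z_l=(1+O(\ka^{-4}))R_le^{i\theta_l}$, with a real factor and a continuous argument $\theta_l$. Here $\theta_l(T)=O(\er^3)$ for $l<N$ and $\theta_N(T)=\zeta$. In the variable $s=\gamma_l(t-T)$, for $0\le s\le L^2/2$,
\begin{equation}\label{ang}
\frac{d\theta_l}{ds}=\sin\theta_l+F_l,\qquad F_l=g\frac{R_{l+1}}{R_l}\sin\theta_{l+1}+O(\ka^{-4}),
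\end{equation}
where the first term of $F_l$ is absent for $l=N$. In particular, $|F_l|\le3\ph g$.
\end{lemma}

\begin{proof}
We first show that $e_l\le2R_l$ on $J_l$. By \eqref{prof}, $e_l(T)\le(1+o(1))R_l$, and this settles the case $l=1$. If the bound holds for $l$, then
$$
\int_{J_{l+1}}k_l|U_l|\,dt\le\frac{2L^3}G=o(1),\qquad \er\int_{J_{l+1}}k_l|U_l|^2dt=o(R_{l+1}),
$$
and Lemma \ref{tail} gives the bound for $l+1$.

By \eqref{xeq} and \eqref{Veq},
$$
\dot z_l=iGk_l(w_l+gw_{l+1})z_l+\rho_l,\qquad |\rho_l|\le4k_le_{l-1}^2+2r_l .
$$
On $J_l$ we have $e_{l-1}\le4R_l/\ph$, and $c\la^{2l}\le k_lR_l$ by the choice of $X_*$. So $|\rho_l|\le C\ph^{-2}G^{-1}\gamma_lR_l$. The first term in the equation does not change $|z_l|$, and $L^3\ph^{-2}G^{-1}\le\ka^{-4}$. Therefore $|z_l|=(1+O(\ka^{-4}))R_l$ on $J_l$, and
$$
\frac{d\theta_l}{ds}=\frac{w_l+gw_{l+1}}{R_l}+O(\ka^{-4}).
$$
If $s\le L^2/2$, then $t\in J_{l+1}$. It remains to substitute $w_l=|z_l|\sin\theta_l$ and the same expression for $w_{l+1}$, recalling that $w_{N+1}=0$.
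\end{proof}

Put $S=L^{1/3}$. Note that $2LS\le L^2/2$.

\begin{lemma}\label{l42}
If $\zeta=\pm\pi/2$, then for every $l\le N$
$$
|\theta_l\mp\pi|\le g\qquad\text{whenever}\quad S\le\gamma_l(t-T)\le2LS .
$$
\end{lemma}

\begin{proof}
The relations \eqref{ang} keep their form when all $\theta_l$ change sign. So we may take $\zeta=\pi/2$. Put $h=g/\ka$; then $h\ge\ka^{-3}$ and $\ph g=Lh$. We regard each $\theta_l$ as a function of its own variable $s$.

It is enough to find $s_0\in[0,1]$ such that
\begin{equation}\label{seed}
h\le\theta_l(s_0)\le\pi/2,\qquad F_l\ge-h/10\quad\text{on }[s_0,S].
\end{equation}
Indeed, then $d\theta_l/ds\ge\frac12\sin\theta_l$ as long as $h\le\theta_l\le\pi-g$ and $s\le S$. Hence $\log\tan(\theta_l/2)$ grows at a rate of at least $1/2$, and $\theta_l$ reaches $\pi-g$ after a time $O(\log\ka)=o(S)$. It then stays in $[\pi-g,\pi+g]$ up to $s=2LS$, because $|F_l|\le3\ph g<\sin g$.

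For $l=N$, \eqref{seed} holds with $s_0=0$. Let $l<N$, and suppose the lemma is proved for $l+1$. Put
$$
q=\gamma_{l+1}/\gamma_l=\ka R_{l+1}/R_l,\qquad s_0=S/q\le2L^{-2/3}.
$$
For $s\in[s_0,S]$ the variable $qs$ of the shell $l+1$ lies in $[S,2LS]$. There $|\sin\theta_{l+1}|\le g$, so
$$
|F_l|\le2\ph g^2+O(\ka^{-4})=o(h).
$$
On $[0,s_0]$ we use the equation \eqref{ang} for $\theta_{l+1}$ and the bound $\theta_{l+1}(0)\le\pi/2$:
\begin{align*}
\int_0^{s_0}F_l\,ds&=h\int_0^S\sin\theta_{l+1}\,ds+O(\ka^{-4})\\
&=h\Bigl(\theta_{l+1}(S)-\theta_{l+1}(0)-\int_0^SF_{l+1}\,ds\Bigr)+O(\ka^{-4})\ge\Bigl(\frac\pi2-o(1)\Bigr)h .
\end{align*}
By Gronwall's inequality, $|\theta_l|\le4\ph gs_0$ on $[0,s_0]$. Hence
$$
\Bigl|\int_0^{s_0}\sin\theta_l\,ds\Bigr|\le4Lhs_0^2\le16L^{-1/3}h=o(h).
$$
As $\theta_l(0)=O(\er^3)$, we get $h\le\theta_l(s_0)=o(1)$. This proves \eqref{seed}.
\end{proof}

\begin{proof}[Proof of assertion 2) of Theorem \ref{abs}]
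Put $T_1=T+S/\gamma_1$ and let $|\theta|\le\pi-g$. For fixed $N$ the angle $\theta_1(T_1)$ depends continuously on $\zeta$, because $z_1\ne0$ on $J_1$. By Lemma \ref{l42}, some $\zeta=\zeta_N$ gives $\theta_1(T_1)=\theta$.

Apply Lemma \ref{comp} to these solutions, with $t_0=T$. Attach the limit to the solution on $[0,T]$ from \S\ref{s3}. Adding the two energy inequalities, we see that the result is a Leray--Hopf solution with data $a$. It satisfies
$$
z_1(T_1)=|z_1(T_1)|e^{i\theta},\qquad |z_1(T_1)|=(1+o(1))R_1=(1+o(1))\|a\| .
$$
Different $\theta$ therefore give different solutions. Since $\|u(T_1)\|\le\|a\|$, the part of $u(T_1)$ orthogonal to $\psi_{1,1}$ and $\psi_{1,2}$ has norm $o(1)\|a\|$. Every real angle lies within $g=o(1)$ of $[-\pi+g,\pi-g]$ modulo $2\pi$, and the assertion follows.
\end{proof}

\section{The energy equality}\label{s5}

Let $m\ge3$. Define $Q_\sharp\in\mathcal Q_m$ at the point $\bigl((x,w,p,\dots),\,\cdot\,\bigr)$ by
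$$
Q_\sharp^0=Q_*^0+\tfrac\de2(-xp,\ 0,\ x^2,\ 0,\dots,0),\qquad Q_\sharp^1=Q_*^1 .
$$
Then $\|Q_\sharp-Q_*\|<\de$. The new term transfers energy from $x_n$ to the third coordinate $p_n=(u,\psi_{n,3})$ of the same shell. It is too weak to stop the cascade, but it prevents a loss of energy at infinity.

\begin{theorem}\label{eq}
For $Q=Q_\sharp$ and any $a\in\H$, every Leray--Hopf solution of \eqref{asys} satisfies the energy equality and belongs to $C([0,\infty);\H)$.
\end{theorem}

\begin{proof}
Here $C$ may depend on all parameters and on $\|a\|$, but not on $n$ or $N$. Put
$$
D_n=|a_n|^2+\la^{2n}\int_0^\infty|U_n|^2dt,\qquad \Phi_n=\int_0^\infty|\Pi_n|\,dt .
$$
By \eqref{ei}, $\sum D_n<\infty$. We have $\Pi_n=k_nx_nx_{n+1}(x_{n+1}+\er x_n)$, so $\Phi_n\le C\ka^n$ and
\begin{equation}\label{Pi}
|\Pi_n|\le k_{n+1}x_{n+1}^2|U_n|+k_nx_n^2|U_{n+1}| .
\end{equation}
By \eqref{bal}, the energy equality follows if $\Phi_n\to0$.

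Fix $n$. Let $I_i=[i\la^{-2n},(i+1)\la^{-2n}]$, $i\ge0$, and let $l\in\{n,n+1\}$. The subspaces $\H_{l,j}$ reduce $A$, so
$$
p_l(t)=(e^{-tA}a_l,\psi_{l,3})+\frac\de2\int_0^t\bigl(e^{-(t-\tau)A}\psi_{l,3},\psi_{l,3}\bigr)k_lx_l(\tau)^2d\tau .
$$
The kernel is at least $\exp(-c\la^{2l}(t-\tau))$. Hence, for $t\in I_{i+1}$,
$$
\int_{I_i}k_lx_l^2\,d\tau\le C\bigl(|U_l(t)|+|e^{-tA}a_l|\bigr).
$$
Square this, average over $I_{i+1}$ and sum over $i$:
\begin{equation}\label{w1}
\sum_i\Bigl(\int_{I_i}k_lx_l^2\,d\tau\Bigr)^2\le CD_l .
\end{equation}
The maximum of $|U_l|^2$ on $I_i$ is at most its mean plus its variation. So \eqref{bal} gives
\begin{equation}\label{w2}
\sum_i\max_{I_i}|U_l|^2\le C(D_l+\Phi_{l-1}+\Phi_l).
\end{equation}
Put $E_n=D_n+D_{n+1}$ and $\nu=1/(2\ka)$. From \eqref{Pi}--\eqref{w2} and the Cauchy inequality,
$$
\Phi_n\le CE_n^{1/2}(E_n+\Phi_{n-1}+\Phi_n+\Phi_{n+1})^{1/2}\le CE_n+\frac\nu6(\Phi_{n-1}+\Phi_n+\Phi_{n+1}).
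$$
Multiply by $\nu^{|n-N|}$ and sum over $n$. The sum $\Sigma_N=\sum_n\nu^{|n-N|}\Phi_n$ is finite, and the last term contributes at most $\Sigma_N/2$. Therefore
$$
\Phi_N\le\Sigma_N\le C\sum_n\nu^{|n-N|}E_n\longrightarrow0,\qquad N\to\infty .
$$
This proves the energy equality. The solution is weakly continuous and its norm is continuous, so it is continuous in $\H$.
\end{proof}

Theorem \ref{main} follows from Theorems \ref{abs} and \ref{eq}, with $\mathcal O=\{Q:\|Q-Q_*\|<\de\}$.

\section{Proof of Theorem \ref{avg}}\label{s6}

Let $\H$ be the space of divergence-free fields in $L_2(\R^3;\R^3)$, let $P$ be the projection on it, and put
$$
B(u,v)=-\tfrac12P\bigl((u\cdot\nabla)v+(v\cdot\nabla)u\bigr),\qquad (\Dil_\mu u)(x)=\mu^{3/2}u(\mu x).
$$
According to \cite[\S1.1]{T}, $\tilde B$ is an \emph{averaged Euler bilinear operator} if
$$
(\tilde B(u,v),z)=\mathbb E\,\bigl(B(\mathcal T_1u,\mathcal T_2v),\mathcal T_3z\bigr),\qquad \mathcal T_i=m_i(D)\Rot_i\Dil_{\mu_i}.
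$$
Here $\Rot_i$ are random rotations, $\mu_i$ are random numbers in a fixed compact subset of $(0,\infty)$, and $m_i(D)$ are random real Fourier multipliers of order zero. It is required that $\mathbb E\prod_i\|m_i\|_{j_i}<\infty$ for all $j_1,j_2,j_3$, where $\|m\|_j=\sup|\xi|^j|\nabla^jm(\xi)|$.

This class is closed under finite linear combinations. It is also closed under applying a fixed dilation, or a fixed real multiplier of order zero, to any one of $u,v,z$. Indeed, moving a multiplier through a rotation or a dilation does not change its seminorms.

\begin{theorem}[{\cite[Definition 3.1 and Theorem 3.2]{T}}]\label{tao}
Let $\epsilon_0>0$ be a sufficiently small absolute constant and $r=1+\epsilon_0$. Let $f_1,f_2,f_3$ be real Schwartz fields with Fourier transforms supported in $\{1-2\epsilon_0\le|\xi|\le1+2\epsilon_0\}$. Then
$$
\sum_{k\in\mathbb Z}r^{5k/2}(u,\Dil_{r^k}f_1)(v,\Dil_{r^k}f_2)(z,\Dil_{r^k}f_3)
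$$
is the trilinear form of an averaged Euler bilinear operator.
\end{theorem}

Put $\be=5/(2\alpha)>2$, $\Lambda=r^M$ and $\la=\Lambda^\alpha$, with an integer $M$ so large that $\la\ge\la_0(\be)$. Then $k_n=\Lambda^{5n/2}$. Choose three disjoint open sets $\Omega_j=-\Omega_j$ in the annulus $\Gamma=\{1\le|\xi|\le1+\epsilon_0/2\}$. Choose real divergence-free Schwartz fields $\psi_j$ with $\|\psi_j\|=1$ and $\operatorname{supp}\hat\psi_j\subset\Omega_j$. Define
$$
\psi_{n,j}=\Dil_{\Lambda^n}\psi_j,\qquad \H_{n,j}=\{u\in\H:\ \hat u=0\text{ a.e. outside }\Lambda^n\Omega_j\}.
$$
The assumptions of \S\ref{s2} hold with $m=3$ and $A=(-\Delta)^\alpha$. Let $\tilde Q$ be the symmetric bilinear map with $\tilde Q(\xi,\xi)=Q_\sharp(\xi)$, and define $\tilde B$ by
$$
(\tilde B(u,v),z)=\sum_{n\ge1}k_n\,\tilde Q\bigl((u_n,u_{n+1}),(v_n,v_{n+1})\bigr)\cdot(z_n,z_{n+1}).
$$
This operator is symmetric, $(\tilde B(u,u),u)=0$, and $\tilde B(u,u)=\sum_nN_n(u)$.

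Its form is a finite linear combination of the forms
\begin{equation}\label{form}
\sum_{n\ge1}\Lambda^{5n/2}(\Dil_{\Lambda^{-i_1}}u,\psi_{n,j_1})(\Dil_{\Lambda^{-i_2}}v,\psi_{n,j_2})(\Dil_{\Lambda^{-i_3}}z,\psi_{n,j_3}),
\end{equation}
where $i_1,i_2,i_3\in\{0,1\}$. The annuli $r^k\Gamma$ are separated by gaps proportional to their radii. So there is a real radial multiplier $\chi$ of order zero which equals $1$ on $r^k\Gamma$ for $k=M,2M,\dots$ and vanishes on all other $r^k\Gamma$. Then \eqref{form} is the form of Theorem \ref{tao} with $f_i=\psi_{j_i}$, evaluated at
$$
\chi(D)\Dil_{\Lambda^{-i_1}}u,\qquad \Dil_{\Lambda^{-i_2}}v,\qquad \Dil_{\Lambda^{-i_3}}z .
$$
Hence $\tilde B$ is an averaged Euler bilinear operator.

A Leray--Hopf solution of \eqref{ans} is, as usual, a weakly continuous $\H$-valued function which satisfies \eqref{ei} and solves the equation against divergence-free test fields. Since
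$$
|(\tilde B(u,u),z)|\le C\|u\|^2\|z\|_{H^{5/2}},
$$
all divergence-free $z\in H^{5/2}$ are admissible test fields. Projecting on the spaces $\H_n$ and on their orthogonal complement shows that the weak formulation is equivalent to \eqref{asys}. Finally, $D(A^\be)=H^5\cap\H$, and $Xa^*$ is a Schwartz field. Theorems \ref{abs} and \ref{eq} now give all the assertions of Theorem \ref{avg}. \qed

\end{document}
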